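\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\tr}{\partial_t+v\cdot\nabla_x}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[The Boltzmann equation with large data]{Global well-posedness for the hard-sphere Boltzmann equation with large data in slabs, annuli and spherical shells}
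\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known constructions of unique global solutions to the spatially inhomogeneous hard-sphere Boltzmann equation all require some quantity to be small. We prove that no smallness is needed for flows that depend on one spatial coordinate. The gas is either spatially periodic or confined between two parallel planes, two coaxial cylinders or two concentric spheres. The walls reflect diffusely, with arbitrary temperatures and tangential velocities compatible with the symmetry. For every Knudsen number, every nonnegative symmetric initial datum bounded by a multiple of $(1+|v|)^{-k}$, $k>7$, generates a unique global solution in the same class. If the walls are at rest at a common temperature, this solution converges exponentially to equilibrium in the weighted supremum norm. In that case global existence and exponential convergence also hold for all nearby data without symmetry. The collision kernel is not truncated. The key step is a pointwise inequality which shows that the gain term can raise the supremum of the solution only through relative motion normal to the walls. An interaction potential and the entropy production control that motion.
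\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Boltzmann equation}
To compare a rarefied gas with a compressible fluid for all time, one first needs a kinetic solution which exists for all time and is determined by its data. In their justification of the compressible Navier-Stokes approximation in bounded domains, Duan and Liu \cite{DL} construct such a solution when the data differ from a constant equilibrium by at most a small multiple of the Knudsen number $\eps$. Compressible flows of physical interest have amplitude of order one. This paper is about the existence, uniqueness and large-time behavior of the kinetic solution at arbitrary amplitude.

We consider
\begin{equation}\label{BE}
\pa_tF+v\cdot\nabla_xF=\frac1\eps Q(F,F),\qquad F|_{t=0}=F_0,
\end{equation}
for $F(t,x,v)\geq0$, with $x$ in a domain $\Om$ of dimension $d\in\{1,2,3\}$ and $v\in\R^3$. We identify $\R^d$ with $\R^d\times\{0\}\subset\R^3$ and write $\hat v$ for the projection of $v$ on $\R^d$. The hard-sphere collision operator is $Q(G,H)=Q_+(G,H)-\nu[G]H$, where
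\[
Q_+(G,H)(v)=\int_{\R^3}\int_{\Sp^2}|v-w|G(v')H(w')\,d\sigma dw,\qquad
\nu[G](v)=\int_{\R^3}|v-w|G(w)\,dw .
\]
Here $d\sigma$ is the uniform probability measure and
\[
v'=\tfrac12(v+w)+\tfrac12|v-w|\sigma,\qquad w'=\tfrac12(v+w)-\tfrac12|v-w|\sigma .
\]
This is the operator with kernel $|(v-w)\cdot\omega|$, divided by $2\pi$. Note that $Q_+(G,H)=Q_+(H,G)$.

Let $n$ be the outer unit normal of $\Om$. At $x\in\pa\Om$ we impose diffuse reflection,
\begin{equation}\label{BC}
F(t,x,v)=M^w(x,v)\int_{w\cdot n>0}F(t,x,w)\,w\cdot n\,dw\quad\text{for }v\cdot n<0,\qquad
M^w=\frac{1}{2\pi\theta_w^2}e^{-\frac{|v-u_w|^2}{2\theta_w}},
\end{equation}
with wall temperature $\theta_w(x)>0$ and wall velocity $u_w(x)\in\R^3$, $u_w\cdot n=0$.

\subsection{Symmetric flows}
Fix $0<r_0<r_1$. Put $r(x)=x$ if $d=1$, and $r(x)=|x|$ if $d=2,3$. Our domains are
\begin{equation}\label{dom}
\Om=\{x\in\R^d:\ r_0<r(x)<r_1\},
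\end{equation}
that is, a slab, an annulus or a spherical shell. We set $e(x)=\nabla r(x)$. We also allow $\Om=\T=\R/\mathbb Z$. Then $e=(1,0,0)$ and all boundary terms are absent.

A function is called \emph{symmetric} if $F(Rx,Rv)=F(x,v)$ for all $R\in SO(d)$, where $R$ acts on the first $d$ coordinates. For $d=1$ this is no restriction. We always assume that $M^w$ is symmetric. Thus the two walls may have different temperatures, plates may slide, and cylinders may slide and rotate.

Let $\jb v=(1+|v|^2)^{1/2}$, and let $L^\infty_k$ be the space with norm
\[
\|F\|_k=\operatorname*{ess\,sup}_{x,v}\jb v^k|F(x,v)|.
\]
By a \emph{solution} we mean a nonnegative function which is bounded in $L^\infty_k$ on compact time intervals and satisfies \eqref{BE} and \eqref{BC} along almost every characteristic. Such a function is Lipschitz along characteristics. So its values at each time and its boundary traces are well defined and obey the same bound.

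\subsection{Main results}

\begin{theorem}\label{th1}
Let $\Om$ be given by \eqref{dom}, or let $\Om=\T$. Let $\eps>0$ and $k>7$. For every symmetric $F_0\geq0$ in $L^\infty_k$, the problem \eqref{BE}, \eqref{BC} has a unique solution on $[0,\infty)$. It is symmetric, and for every $T>0$
\begin{equation}\label{main}
\sup_{0\leq t\leq T}\|F(t)\|_k\leq C_T\|F_0\|_k .
\end{equation}
The constant $C_T$ depends only on $T,\eps,k,\Om,M^w$ and an upper bound for
$\iint F_0(\jb v^2+|\log F_0|)\,dxdv$.

If $\Om=\T$ and all derivatives of $F_0$ belong to every $L^\infty_j$, then the same holds for $F(t)$, locally uniformly in $t$. In particular $F$ is then smooth.
\end{theorem}

For the large-time behavior we take the walls of \cite{DL}:
\begin{equation}\label{std}
\theta_w=1,\qquad u_w=0 .
\end{equation}

\begin{theorem}\label{th2}
Assume \eqref{dom} and \eqref{std}. Let $F$ be a nonzero solution given by Theorem \ref{th1}, and set
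\[
\mu(v)=\bar\rho\,(2\pi)^{-3/2}e^{-|v|^2/2},\qquad \bar\rho=|\Om|^{-1}\iint F_0\,dxdv .
\]
Then
\[
\|F(t)-\mu\|_k\leq Ce^{-\lambda t},\qquad t\geq0 .
\]
Here $\lambda>0$ depends only on $\Om$, $k$ and $\bar\rho/\eps$, while $C$ depends on the solution.
\end{theorem}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{th2}, let $d=2$ or $3$. There is $\delta>0$, depending on $F$, with the following property. Every $G_0\geq0$ with $\|G_0-F_0\|_k\leq\delta$, symmetric or not, generates a unique global solution. This solution converges exponentially in $L^\infty_{k-1}$ to the multiple of $\mu$ that has the mass of $G_0$.
\end{corollary}

\begin{remark}
For $d=3$ and the walls \eqref{std}, our problem is that of \cite{DL} in the bounded domain \eqref{dom}. One may take for $F_0$ any symmetric local Maxwellian with bounded measurable density, velocity and temperature, the temperature being bounded away from zero. Jumps and vacuum are allowed, and the amplitude is unrelated to $\eps$. Corollary \ref{cor} provides fully three-dimensional global solutions with arbitrarily large relative entropy and arbitrarily large spatial variation.
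\end{remark}

\begin{remark}
Our bounds are not uniform as $\eps\to0$, and we do not claim the Navier-Stokes error estimates of \cite{DL} for large data. The assumption $r_0>0$ is essential in Lemma \ref{cross}. Flows in a ball, which may focus at the center, are not covered.
\end{remark}

\subsection{Literature}
For large data, DiPerna and Lions \cite{DiL} constructed global renormalized solutions. Diffuse walls were treated in \cite{Ham,AM}, and convergence to equilibrium in $L^1$ in \cite{AN}. This theory gives neither boundedness nor uniqueness. Indeed, the recent preprint \cite{OA} constructs two renormalized hard-sphere solutions on $\T^3$ with the same initial datum. The rates of convergence of Desvillettes and Villani \cite{DV} are conditional on uniform a priori bounds.

Unique global solutions are known in the spatially homogeneous case \cite{Ca,Ar83}, near it \cite{AEP}, near vacuum \cite{IS} and near equilibrium \cite{Uk}. For the last regime with diffuse walls we refer to Guo \cite{Guo} and to Esposito, Guo, Kim and Marra \cite{EGKM}, and for polynomial weights to \cite{GMM,BG}. Duan, Huang, Wang and Yang \cite{DHWY} and Duan and Wang \cite{DW} admit data that are large in $L^\infty$, provided they are close to equilibrium in an integral sense. The recent works on plane Couette flow \cite{CZ} and on planar Riemann patterns \cite{CKK} are also perturbative.

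In one space dimension the large-data problem has a long history. For discrete velocity models, Crandall and Tartar \cite{Ta} used the entropy to make the mass locally small, and Bony \cite{Bo} introduced an interaction functional related to that of Glimm \cite{Gl}. Cercignani \cite{Ce} carried this functional over to the Boltzmann equation, which led to weak solutions in a slab for truncated kernels \cite{CI}. Arkeryd \cite{Ar88} had earlier obtained large-data solutions under a truncation. The results closest to Theorem \ref{th1} are those of Biryuk, Craig and Panferov \cite{BCP} and of Wynter \cite{Wy}. They give unique global solutions for large one-dimensional data, but they need a cutoff in the relative velocity, which excludes hard spheres. For the BGK model in a slab see \cite{CS}. As far as we know, Theorem \ref{th1} is new even on $\T$, and Theorem \ref{th2} is the first result on exponential relaxation for inhomogeneous hard spheres that assumes neither smallness nor a priori bounds.

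\subsection{Strategy of the proof}
The central quantity is the collision frequency computed with the normal component of the relative velocity only:
\[
\La[F](x,v)=\int_{\R^3}|(v-w)\cdot e(x)|\,F(x,w)\,dw .
\]

\medskip
\noindent{\it Part I. The gain term.} We prove that, for every $\ka\in(0,\frac12]$,
\begin{equation}\label{idea}
Q_+(F,F)\leq\|F\|_{L^\infty_v}\big(4\ka\,\nu[F]+2\ka^{-3}\La[F]\big).
\end{equation}
Particles with the same normal velocity and different tangential velocities collide without being separated by transport, so one-dimensional dispersion says nothing about them. Inequality \eqref{idea} shows that the loss term absorbs their effect on the supremum of $F$. This needs no upper or lower bound on $\nu[F]$. For large velocities we add the classical computation on planes of Carleman and Arkeryd \cite{Ca,Ar83}.

\medskip
\noindent{\it Part II. Counting crossings.} The integral of $\La[F]$ along the path of a particle measures how much gas crosses the level set of $r$ carried by that particle. Two free particles have the same value of $r$ at most twice. So this integral is controlled by the nearby mass, the flux from the walls and the number of collisions. To bound the number of collisions we compare each collision with its reverse through the entropy production, a device from \cite{DiL}. This gives
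\[
\int F\nu[F]\,dv\leq 8\int F\La[F]\,dv+4D(F),
\]
where $D(F)$ is dominated by the entropy production. Counting crossings bounds the space-time integral of $F\La[F]$ by a constant plus the local mass times the number of collisions. As in \cite{Ta}, the entropy makes the local mass small, and the estimate closes. The functional of \cite{Bo,Ce} controls the square of the normal relative velocity. Ours controls its first power, which is what hard spheres require at small relative speed.

\medskip
\noindent{\it Part III. Large time.} The bound on the number of collisions and the finiteness of the total entropy production give $Q(F,F)\to0$ and $F\to\mu$ in $L^1$. Counting crossings for $|F-\mu|$ turns this into smallness along characteristics, and \eqref{idea} then gives convergence in $L^\infty_k$. The exponential rate comes from the linearized theory.

\subsection{Organization of the paper}
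Section \ref{s2} contains the pointwise bounds for the gain term. The $L^1$ and $L^\infty$ a priori estimates are proved in Sections \ref{s3} and \ref{s4}. Theorem \ref{th1} is proved in Section \ref{s5}, and Theorem \ref{th2} and Corollary \ref{cor} in Section \ref{s6}. The appendix treats decay near equilibrium.

\medskip
\noindent{\it Notations.}
\begin{itemize}
\item Since \eqref{BC} is linear, we may replace $F$ by $F/\eps$. \emph{From now on $\eps=1$.}
\item We put $\ga_\pm=\{(x,v)\in\pa\Om\times\R^3:\pm v\cdot n>0\}$ and $d\ga=|v\cdot n|dS_xdv$. For $x\in\pa\Om$, the measure $M^w|v\cdot n|dv$ has mass one on each of the half-spaces $\pm v\cdot n>0$. An integral $\iint$ without further indication is over $\Om\times\R^3$.
\item A \emph{segment} is a piece $(\tau,x+\tau\hat v,v)$, $s<\tau<t$, of a characteristic that stays in $\Om$. Time integrals of functions of $(\tau,x,v)$ are taken along it. Statements about segments hold for almost every characteristic.
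\item On a time interval $J$ we write $\nn h_j=\sup_{t\in J}\|h(t)\|_j$. The norm $\|\cdot\|_j$ is also used for functions of $v$ alone.
\item For $1\leq A\leq\infty$ we set
\[
\La_A[G](x,v)=\int_{\jb v\leq A\jb w}|(v-w)\cdot e(x)|\,G(x,w)\,dw,
\]
so that $\La_\infty=\La$.
\end{itemize}

\section{Estimates on the gain term}\label{s2}

In this section all functions depend on $v$ only, and $e$ is a fixed unit vector. We use Carleman's representation
\begin{equation}\label{carl}
\begin{split}
Q_+(G,H)(v)&=\frac1\pi\int_{\R^3}\int_{\R^3}G(v+\xi)H(v+\xi_*)\,\delta(\xi\cdot\xi_*)\,d\xi d\xi_*\\
&=\frac1\pi\int_{\R^3}\frac{G(v+\xi)}{|\xi|}\int_{\xi^\perp}H(v+\xi_*)\,d\xi_*\,d\xi .
\end{split}
\end{equation}
It follows from the weak form of $Q_+$, because the measure $\delta((v'-v)\cdot(w'-v))\,dv$ is uniform on the sphere with diameter $[v',w']$ and has mass $\pi|v'-w'|$.

\begin{lemma}\label{key}
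For $G\geq0$ and $0<\ka\leq\frac12$,
\[
Q_+(G,G)\leq\|G\|_{L^\infty}\big(4\ka\,\nu[G]+2\ka^{-3}\La[G]\big).
\]
\end{lemma}

\begin{proof}
Call $\xi$ \emph{flat} if $|\xi\cdot e|\leq\ka|\xi|$. Consider three sets of pairs $(\xi,\xi_*)$:
\[
E_1=\{\xi,\xi_*\text{ flat},\ |\xi_*|\leq|\xi|\},\quad
E_2=\{|\xi_*|\leq\ka|\xi|\},\quad
E_3=\{\xi\text{ not flat},\ |\xi_*|\leq|\xi|/\ka\}.
\]
Up to exchanging $\xi$ and $\xi_*$, every pair belongs to one of them. This is clear if both vectors are flat. If $\xi$ is not flat and $(\xi,\xi_*)\notin E_3$, then $(\xi_*,\xi)\in E_2$.

Let $a_i(\xi)$ be the area of $\{\xi_*\in\xi^\perp:(\xi,\xi_*)\in E_i\}$. By the symmetry of \eqref{carl},
\[
Q_+(G,G)(v)\leq\frac2\pi\|G\|_{L^\infty}\int G(v+\xi)\,\frac{a_1(\xi)+a_2(\xi)+a_3(\xi)}{|\xi|}\,d\xi .
\]
We have $a_2=\pi\ka^2|\xi|^2$ and $a_3\leq\pi\ka^{-3}|\xi||\xi\cdot e|$.

If $\xi$ is flat, the projection of $e$ on $\xi^\perp$ has length at least $\sqrt3/2$. Let $\phi$ be the angle between this projection and a flat vector $\xi_*\in\xi^\perp$. Then $|\cos\phi|\leq2\ka/\sqrt3$. Such angles form a set of measure $4\arcsin(2\ka/\sqrt3)\leq4\pi\ka/\sqrt3$, so $a_1\leq2\pi\ka|\xi|^2/\sqrt3$. Since $4\ka/\sqrt3+2\ka^2\leq4\ka$, the lemma follows.
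\end{proof}

We now insert weights. Given $\beta\in(0,\frac12]$, $V\geq1$ and $v\in\R^3$, define
\[
\Sigma=\{w:|w|\leq\beta|v|\}\quad\text{if }|v|>V,\qquad \Sigma=\emptyset\quad\text{if }|v|\leq V .
\]
In expressions evaluated at $v$ we write $G^\flat=G\one_\Sigma$ and $G^\sharp=G-G^\flat$. With $A=\max\{\beta^{-1},\jb V\}$,
\begin{equation}\label{sharp}
w\notin\Sigma\quad\Longrightarrow\quad\jb v\leq A\jb w .
\end{equation}
If $\xi\perp\xi_*$, then $|v+\xi|^2+|v+\xi_*|^2=|v|^2+|v+\xi+\xi_*|^2\geq|v|^2$. Hence, if one of the two arguments in \eqref{carl} lies in $\Sigma$, the other has modulus greater than $|v|/2$. In particular $Q_+(G^\flat,H^\flat)(v)=0$.

\begin{lemma}\label{weight}
Let $j>6$ and fix $q$ with $\frac4{j-2}<q<1$. There are $\beta\in(0,\frac12]$ and $V_0\geq1$ such that, for all $V\geq V_0$, $G\geq0$ and $h$,
\begin{align}
2\jb v^jQ_+(G^\flat,|h|)&\leq q\one_{|v|>V}\,\nu[G]\,\|h\|_j,\label{slow}\\
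\jb v^jQ_+(G,G)&\leq\|G\|_j\big\{(q\one_{|v|>V}+V^{-1})\nu[G]+C_V\La_A[G]\big\},\label{quad}\\
2\jb v^jQ_+(G,|h|)&\leq\|h\|_j\big\{q\one_{|v|>V}\,\nu[G]+C_V\|G\|_{j+1}\big\}.\label{bil}
\end{align}
\end{lemma}

\begin{proof}
Put $W(w)=\jb w^{-j}$. The integral of $W$ over a plane at distance $s$ from the origin is $2\pi\jb s^{2-j}/(j-2)$. If $v+\xi\in\Sigma$, then $|\xi|\geq(1-\beta)|v|$, and the plane $v+\xi^\perp$ is at distance
\[
\frac{|v\cdot\xi|}{|\xi|}\geq\frac{1-\beta}{1+\beta}|v|
\]
from the origin. So \eqref{carl} gives, for $|v|>V$,
\[
2\jb v^jQ_+(G^\flat,W)\leq\frac4{j-2}\Big(\frac{\jb v}{|v|}\Big)^j\Big(\frac{1+\beta}{1-\beta}\Big)^{j-2}\frac{\nu[G]}{(1-\beta)^2}.
\]
This proves \eqref{slow} for small $\beta$ and large $V_0$.

Next, $Q_+(G,G)=2Q_+(G^\flat,G)+Q_+(G^\sharp,G^\sharp)$. By \eqref{sharp}, we have $\|G^\sharp\|_{L^\infty}\leq A^j\jb v^{-j}\|G\|_j$ and $\La[G^\sharp]\leq\La_A[G]$. Apply Lemma \ref{key} to $G^\sharp$ with $4\ka A^j=V^{-1}$. Together with \eqref{slow}, this gives \eqref{quad}.

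Finally, write
\[
Q_+(G,|h|)=Q_+(G^\flat,|h|)+Q_+(G^\sharp,|h|^\flat)+Q_+(G^\sharp,|h|^\sharp).
\]
The first term is estimated by \eqref{slow}. In the second, $G$ is evaluated only at points $|w|\geq|v|/2$, where $G\leq2\jb v^{-1}\|G\|_{j+1}W$. By \eqref{slow} and $\nu[|h|]\leq C\jb v\|h\|_j$, this term is at most $C\jb v^{-j}\|G\|_{j+1}\|h\|_j$. The third term is at most $\|G\|_j\|h\|_jQ_+(W^\sharp,W^\sharp)$. Since $\nu[W^\sharp]\leq CA$ by \eqref{sharp}, Lemma \ref{key} gives $Q_+(W^\sharp,W^\sharp)\leq C_V\jb v^{-j}$. This proves \eqref{bil}.
\end{proof}

We will also use the crude bounds
\begin{equation}\label{crude}
\La_A[G]\leq CA\|G\|_5,\qquad |Q(g,h)|\leq C\jb v^{1-j}\|g\|_j\|h\|_j\quad(j>6).
\end{equation}
The first is immediate, and the second follows from \eqref{quad} with $G=W$.

\section{$L^1$ estimates}\label{s3}

In this section $F$ is a symmetric solution on $[0,T]$ with
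\begin{equation}\label{E}
\iint F_0(\jb v^2+|\log F_0|)\leq E .
\end{equation}
Constants $C(E,T)$ may depend on $\Om$ and $M^w$. They are nondecreasing in $T$ and do not depend on any $L^\infty$ norm of $F$.

Let $z(t,x)=\int_{v\cdot n>0}F\,v\cdot n\,dv$ for $x\in\pa\Om$, and put
\[
D(F)=\int_{\R^3\times\R^3\times\Sp^2}|v-w|\Big(\sqrt{F(v')F(w')}-\sqrt{F(v)F(w)}\Big)^2d\sigma dwdv .
\]
We introduce four nonnegative functions of time:
\[
\CC=\iint Q_+(F,F)=\iint F\nu[F],\qquad Z=\int_{\ga_-}F\,d\ga=\int_{\ga_+}F\,d\ga,
\]
\[
\CD=\int_\Om D(F)\,dx,\qquad \CI=\int_{\ga_+}F\log\frac{F}{zM^w}\,d\ga .
\]
The first lemma is classical, cf.\ \cite{Ham,AM}. We include a proof for our class of solutions.

\begin{lemma}\label{entropy}
The mass of $F$ is conserved, and
\[
\sup_{t\leq T}\iint F(\jb v^2+|\log F|)+\int_0^T(Z+\CD+\CI)\,dt\leq C(E,T).
\]
Under \eqref{std}, the same bound without the term $Z$ holds with a constant independent of $T$.
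\end{lemma}

\begin{proof}
Conservation of mass follows from \eqref{BC}. Extend $n$ smoothly to $\overline\Om$ and let $\varphi=1+|v+Ln(x)|^2$. For each $x$ this is a collision invariant. It is comparable to $\jb v^2$, and $|v\cdot\nabla_x\varphi|\leq C\varphi$. On $\ga_+$ we have $\varphi\geq\jb v^2+L^2$. If $L$ is large, then
\[
\int_{v\cdot n<0}\varphi M^w|v\cdot n|\,dv\leq L^2+C-cL\leq L^2 .
\]
Therefore
\[
\frac d{dt}\iint\varphi F+\int_{\ga_+}\jb v^2F\,d\ga\leq C\iint\varphi F .
\]
Gronwall's lemma bounds the energy and $\int_0^T\int_{\ga_+}\jb v^2F\,d\ga dt$.

For the entropy, let $F_\delta=F+\delta\jb v^{-k}$. By \eqref{crude},
\[
(\tr)F_\delta=Q(F_\delta,F_\delta)+O(\delta\jb v^{1-k}),
\]
and $|\log F_\delta|\leq C(1+|\log\delta|+\log\jb v)$. Multiply by $1+\log F_\delta$, integrate, and symmetrize the collision integral. Use $(a-b)\log(a/b)\geq4(\sqrt a-\sqrt b)^2$ and let $\delta\to0$. We obtain
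\[
\iint F\log F(t)+\int_0^t\Big\{\CD+\int_{\pa\Om\times\R^3}F\log F\,v\cdot n\,dS_xdv\Big\}ds\leq\iint F_0\log F_0 .
\]
By \eqref{BC}, the boundary integral equals $\CI+\int_{\pa\Om\times\R^3}F\log M^w\,v\cdot n\,dS_xdv$. The last term is bounded in modulus by $C\int_{\ga_+}\jb v^2F\,d\ga$. Under \eqref{std} it equals $\frac d{dt}\iint\frac12|v|^2F$. Both assertions now follow from the elementary inequality
\[
F|\log F|\leq F\log F+\tfrac14|v|^2F+Ce^{-|v|^2/16}.\qedhere
\]
\end{proof}

For $0<\ell\leq\infty$ let $\chi(s)=(1-|s|/\ell)_+$, and define the local mass
\[
m_\ell[g]=\sup_{x\in\Om}\iint\chi(r(x)-r(y))\,g(y,w)\,dydw .
\]
On $\T$ we require $\ell\leq\frac12$ and read $r(x)-r(y)$ as the representative of $x-y$ in $[-\frac12,\frac12)$. Separating the sets $\{|w|>B\}$ and $\{F>B\}$ for $B\geq2$, we get from Lemma \ref{entropy}
\begin{equation}\label{local}
\sup_{t\leq T}m_\ell[F(t)]\leq C(E,T)\big(\ell B^4+B^{-2}+(\log B)^{-1}\big).
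\end{equation}
So the local mass tends to zero with $\ell$, at a rate that depends only on $E$ and $T$.

The next lemma is the only place in the proof of \eqref{main} where the symmetry of $F$ is used. Set $c_0=1$ if $d=1$, and $c_0=|\Sp^{d-1}|r_0^{d-1}$ if $d=2,3$.

\begin{lemma}\label{cross}
Let $g\geq0$ be symmetric, bounded in $L^\infty_5$ and Lipschitz along characteristics. Assume that $(\tr)g\leq S$, where $S\geq0$ is integrable. Given $A$ and $\ell$, there is a function $\Phi$ with $0\leq\Phi(t,x,v)\leq2m_\ell[g(t)]$ such that, along segments,
\begin{equation}\label{cr}
c_0\int_s^t\La_A[g]\,d\tau\leq\Phi(s)-\Phi(t)+2\int_s^t\CR\,d\tau,
\end{equation}
where
\[
\CR(\tau,x,v)=\iint\chi(r(x)-r(y))S\,dydw+\frac1\ell\iint\one_{\jb v\leq A\jb w}(|v|+|w|)\,g\,dydw+\int_{\ga_-}g\,d\ga .
\]
\end{lemma}

\begin{proof}
Let
\[
\CN(x,v;y,w)=\#\{\tau>0:\ r(x+\tau\hat v)=r(y+\tau\hat w)\}.
\]
The times counted here are the zeros of a polynomial of degree at most two. For fixed $(x,v)$, this polynomial vanishes identically only on a null set of $(y,w)$, which we discard. Hence $\CN\leq2$. Define
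\[
\Phi(t,x,v)=\iint\one_{\jb v\leq A\jb w}\,\chi(r(x)-r(y))\,\CN(x,v;y,w)\,g(t,y,w)\,dydw .
\]
On $\T$ we lift to $\R$, extend $g$ periodically and integrate over $y\in\R$. The factor $\chi$ then restricts the integral to one period.

Fix a segment $X(\tau)=x+\tau\hat v$, $s<\tau<t$, and a second line $Y(\tau)=y+\tau\hat w$. Call $\tau$ a \emph{crossing time} if $r(X(\tau))=r(Y(\tau))$. At a crossing time in $(s,t)$ we have $Y(\tau)\in\Om$. Consider
\[
p(\tau)=\chi\big(r(X(\tau))-r(Y(\tau))\big)\,\CN(X(\tau),v;Y(\tau),w)\,g(\tau,Y(\tau),w),
\]
with $p=0$ when $Y(\tau)\notin\Om$. This function changes in the following ways.
\begin{itemize}
\item At a crossing time, $\chi=1$ and $\CN$ drops by one. So $p$ drops by $g(\tau,Y(\tau),w)$.
\item When $Y$ enters $\Om$, $p$ jumps up by at most twice the incoming trace of $g$. When $Y$ leaves $\Om$, $p$ does not increase.
\item Between these times, $p'\leq2\chi S+2|\chi'|(|v|+|w|)g$.
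\end{itemize}
Sum these contributions, and integrate over $y\in\R^d$ and over $\{w:\jb v\leq A\jb w\}$. We find that the right side of \eqref{cr} is at least
\begin{equation}\label{count}
\int_{\jb v\leq A\jb w}\int_{\R^d}\ \sum_{\text{crossing times }\tau\in(s,t)}g(\tau,y+\tau\hat w,w)\,dydw .
\end{equation}

Put $\varrho(\tau)=r(X(\tau))$, so that $\varrho'=v\cdot e(X)$. For fixed $w$, the crossing times of the line through $y$ correspond to the preimages of $y$ under
\[
(s,t)\times\Sp^{d-1}\ni(\tau,\omega)\longmapsto\varrho(\tau)\omega-\tau\hat w .
\]
For $d=1$, replace $\Sp^{0}$ by the single point $\omega=1$. The Jacobian of this map is $\varrho^{d-1}|\varrho'-w\cdot\omega|$. By the area formula, \eqref{count} equals
\[
\int_s^t\varrho^{d-1}\int_{\Sp^{d-1}}\int_{\jb v\leq A\jb w}|v\cdot e(X)-w\cdot\omega|\,g(\tau,\varrho\omega,w)\,dwd\omega d\tau .
\]
Since $g$ is symmetric, a rotation taking $\omega$ to $e(X)$ shows that the inner integral equals $\La_A[g](\tau,X,v)$. More precisely, after averaging in $\omega$ this identity holds outside a null set of $(\tau,X)$. By Fubini's theorem it holds at almost every time on almost every characteristic. This proves \eqref{cr}.
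\end{proof}

\begin{proposition}\label{coll}
We have $\int_0^T\CC\,dt\leq C(E,T)$.
\end{proposition}

\begin{proof}
Fix $(t,x)$. The set $\{\sigma:|\sigma\cdot e|\geq\frac12\}$ has measure $\frac12$. Using $a\leq2b+2(\sqrt a-\sqrt b)^2$, we get
\[
\begin{split}
\int F\nu[F]\,dv&=2\int_{|\sigma\cdot e|\geq1/2}|v-w|F(v)F(w)\,d\sigma dwdv\\
&\leq4\int_{|\sigma\cdot e|\geq1/2}|v-w|F(v')F(w')\,d\sigma dwdv+4D(F).
\end{split}
\]
On the domain of integration, $|v-w|\leq2|(v'-w')\cdot e|$. Exchanging pre- and post-collisional velocities gives
\begin{equation}\label{reverse}
\int F\nu[F]\,dv\leq8\int F\La[F]\,dv+4D(F).
\end{equation}

Apply Lemma \ref{cross} with $g=F$, $S=Q_+(F,F)$ and $A=\infty$. By \eqref{cr}, $\Phi$ has bounded variation along segments, and $d\Phi\leq(2\CR-c_0\La[F])\,d\tau$. Since $F$ is nonnegative and Lipschitz along segments,
\[
d(F\Phi)+c_0F\La[F]\,d\tau\leq\big(\Phi\,Q_+(F,F)+2F\CR\big)\,d\tau .
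\]
Integrate over all maximal segments in $(0,T)\times\Om$. Each of them starts at $t=0$ or on $\ga_-$. Write $m=\sup_{t\leq T}m_\ell[F(t)]$, and recall that the total mass is at most $E$. Then
\[
\iint\Phi\,Q_+(F,F)\leq2m\,\CC,\qquad
\iint F\CR\leq m\,\CC+\frac{2E}\ell\iint|v|F+EZ .
\]
The starting points contribute at most $2m(E+\int_0^TZ\,dt)$. By Lemma \ref{entropy},
\[
c_0\int_0^T\!\!\iint F\La[F]\,dt\leq4m\int_0^T\CC\,dt+C(E,T)(1+\ell^{-1}).
\]
By \eqref{local} we can choose $\ell=\ell(E,T)$ so that $m\leq c_0/64$. Then \eqref{reverse} gives
\[
\int_0^T\CC\,dt\leq\frac12\int_0^T\CC\,dt+C(E,T).
\]
The integral is finite because $F$ is bounded in $L^\infty_k$, so the proposition follows.
\end{proof}

\section{$L^\infty$ estimates}\label{s4}

We start from the linear problem
\begin{equation}\label{lin}
(\tr+\alpha)h=S\quad\text{on }J=[t_0,t_1],\qquad h\text{ satisfies \eqref{BC}},
\end{equation}
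where $0\leq\alpha(t,x,v)\leq C\jb v$, $S$ is bounded, and $h(t_0)$ is given. No symmetry of $\alpha$, $S$ or $h$ is assumed. Let $t_b(x,v)=\inf\{\tau>0:x-\tau\hat v\notin\Om\}$ and $x_b=x-t_b\hat v$. Define
\[
\vartheta=\operatorname*{ess\,sup}_{t\in J,\ x\in\pa\Om}\ \int_{v\cdot n>0,\ t_b<t-t_0}\exp\Big(-\int_{t-t_b}^t\alpha\Big)M^w(x_b,v)\,v\cdot n\,dv,
\]
with $\vartheta=0$ on $\T$.

We need $\vartheta<1$ in two situations. Note that $t_b>0$ on $\ga_+$, and that $\pa\Om$ consists of two points up to rotation. By dominated convergence, there is $\tau_0>0$ such that
\begin{equation}\label{short}
\vartheta\leq\tfrac12\quad\text{whenever }|J|\leq\tau_0 .
\end{equation}
Moreover, under \eqref{std}, for every $c>0$,
\begin{equation}\label{long}
\vartheta_c:=\max_{x\in\pa\Om}\int_{v\cdot n>0}e^{-ct_b}M^w\,v\cdot n\,dv<1 .
\end{equation}

\begin{lemma}\label{linear}
Let $j\geq5$, $V\geq1$, $h(t_0)\in L^\infty_j$ and $\vartheta\leq\bar\vartheta<1$. Suppose that on segments in $J$
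\begin{equation}\label{duh}
\jb v^j\int_s^t\exp\Big(-\int_\tau^t\alpha\Big)|S|\,d\tau\leq B_1\one_{|v|>V}+B_2 .
\end{equation}
Then \eqref{lin} has a unique solution bounded in $L^\infty_j$. It is nonnegative if $S$ and $h(t_0)$ are, and
\[
\nn h_j\leq(1+C_1V^{-1})B_1+C_1\big(B_2+\|h(t_0)\|_j\big).
\]
The constant $C_1\geq1$ depends only on $j$, $\bar\vartheta$ and $M^w$.
\end{lemma}

\begin{proof}
Prescribe incoming values $\zeta M^w$ with $\zeta\in L^\infty(J\times\pa\Om)$. Integrating along characteristics back to the time $\max\{t_0,t-t_b\}$ defines $h$, and
\[
|h|\leq\jb v^{-j}\big(\|h(t_0)\|_j+B_1\one_{|v|>V}+B_2\big)+\one_{t_b<t-t_0}\exp\Big(-\int_{t-t_b}^t\alpha\Big)M^w(x_b,v)\|\zeta\|_{L^\infty}.
\]
The map that sends $\zeta$ to the outgoing flux of $h$ is affine and order preserving, and has Lipschitz constant at most $\vartheta$. Its unique fixed point gives the solution. Since $\int_{|v|>V}\jb v^{1-j}dv\leq C/V$, the fixed point satisfies
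\[
(1-\bar\vartheta)\|\zeta\|_{L^\infty}\leq C\big(\|h(t_0)\|_j+B_1/V+B_2\big).
\]
Insert this into the bound for $|h|$.
\end{proof}

For $G\geq0$, let $\eta_J[G]$ be the essential supremum of $\int_s^t\La_A[G]\,d\tau$ over the segments in $J$.

\begin{lemma}\label{step}
Let $j>6$. There are $\bar q<1$, $A<\infty$ and $C$ such that the following holds for $|J|\leq\tau_0$, $G\geq0$ and $\alpha=\nu[G]$. If $S=Q_+(G,G)$, the solution of \eqref{lin} satisfies
\begin{equation}\label{stepa}
\nn h_j\leq C_1\|h(t_0)\|_j+\big(\bar q+C\eta_J[G]\big)\nn G_j .
\end{equation}
If $S=2Q_+(G,g)+S_1$, it satisfies
\begin{equation}\label{stepb}
\nn h_j\leq C_1\|h(t_0)\|_j+\big(\bar q+C|J|\,\nn G_{j+1}\big)\nn g_j+C_1|J|\,\nn{S_1}_j .
\end{equation}
\end{lemma}

\begin{proof}
Take $C_1$ from Lemma \ref{linear} with $\bar\vartheta=\frac12$, and $q$ from Lemma \ref{weight}. Fix $V\geq V_0$ such that $\bar q:=q+2C_1/V<1$. This fixes $A$. On every segment,
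\[
\int_s^t\exp\Big(-\int_\tau^t\alpha\Big)\alpha\,d\tau\leq1 .
\]
In the first case, \eqref{quad} therefore gives \eqref{duh} with
\[
B_1=q\nn G_j,\qquad B_2=\big(V^{-1}+C_V\eta_J[G]\big)\nn G_j .
\]
In the second case, \eqref{bil} gives \eqref{duh} with
\[
B_1=q\nn g_j,\qquad B_2=|J|\big(C_V\nn G_{j+1}\nn g_j+\nn{S_1}_j\big).
\]
Now apply Lemma \ref{linear}.
\end{proof}

We can now prove the main a priori estimate.

\begin{proposition}\label{apriori}
Let $F$ be a symmetric solution on $[0,T]$ satisfying \eqref{E}. Then
\[
\sup_{t\leq T}\|F(t)\|_k\leq C(E,T,k)\|F_0\|_k .
\]
\end{proposition}

\begin{proof}
Use \eqref{stepa} with $j=k$ and $h=G=F$. There is $\eta_0>0$, independent of $F$, such that
\begin{equation}\label{double}
\sup_{t\in J}\|F(t)\|_k\leq\frac{2C_1}{1-\bar q}\|F(t_0)\|_k\qquad\text{if }|J|\leq\tau_0\text{ and }\eta_J[F]\leq\eta_0 .
\end{equation}
Apply Lemma \ref{cross} with $g=F$, $S=Q_+(F,F)$ and the finite $A$ of Lemma \ref{step}. In the second term of $\CR$ we have $|v|+|w|\leq(A+1)\jb w$. So, by Lemma \ref{entropy},
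\[
c_0\,\eta_J[F]\leq2\sup_{t\leq T}m_\ell[F(t)]+2\int_J\Big(\CC+Z+\frac{(A+1)C(E,T)}\ell\Big)dt .
\]
By \eqref{local}, choose $\ell=\ell(E,T,k)$ so that the first term is at most $c_0\eta_0/2$. By Lemma \ref{entropy} and Proposition \ref{coll}, the integral over $[0,T]$ of the last integrand is at most $C(E,T,k)$. Hence $[0,T]$ can be divided into at most $C(E,T,k)$ intervals of length at most $\tau_0$, on each of which the second term is at most $c_0\eta_0/2$. Apply \eqref{double} on these intervals in turn.
\end{proof}

\section{Global-in-time existence}\label{s5}

The local theory does not use symmetry.

\begin{proposition}\label{loc}
Let $k>7$. There is $C_2\geq1$, and for each $B>0$ a time $\tau(B)>0$, such that the following statements hold on $J=[0,\tau]$ whenever $\tau\leq\tau(B)$.
\begin{enumerate}
\item[(i)] If $F_0\geq0$ and $\|F_0\|_k\leq B$, there is a solution with $\nn F_k\leq C_2B$.
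\item[(ii)] Two solutions with $\nn F_k,\nn G_k\leq C_2B$ satisfy $\nn{F-G}_{k-1}\leq C_2\|F_0-G_0\|_{k-1}$.
\item[(iii)] A solution with $\nn F_5\leq B$ satisfies $\nn F_k\leq C_2\|F_0\|_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bar q$ and $C_1$ be the larger of the constants in Lemma \ref{step} for $j=k$ and $j=k-1$. Put $C_2=2C_1/(1-\bar q)$. By \eqref{crude}, $\eta_J[G]\leq C\tau\nn G_5$. So (iii) follows from \eqref{stepa}.

For (i), let $F^0=0$ and solve
\[
(\tr+\nu[F^i])F^{i+1}=Q_+(F^i,F^i),\qquad F^{i+1}(0)=F_0,
\]
with the boundary condition \eqref{BC}. By Lemma \ref{linear}, \eqref{stepa} and induction, $F^i\geq0$ and $\nn{F^i}_k\leq C_2B$ if $\tau(B)$ is small. Set $h^i=F^i-F^{i-1}$ and $G^i=\frac12(F^i+F^{i-1})$. Then
\[
(\tr+\nu[G^i])h^{i+1}=2Q_+(G^i,h^i)-\nu[h^i]G^{i+1},\qquad h^{i+1}(0)=0\quad(i\geq1).
\]
We have $\|\nu[h]G\|_{k-1}\leq C\|h\|_{k-1}\|G\|_k$. So \eqref{stepb} with $j=k-1$ gives
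\[
\nn{h^{i+1}}_{k-1}\leq(\bar q+C\tau B)\nn{h^i}_{k-1}.
\]
For small $\tau(B)$ the sequence converges in $L^\infty_{k-1}$, uniformly on $J$, and its limit is a solution with the required bound. The same estimate applied to $F-G$ proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Proposition \ref{loc} there is a unique maximal solution on an interval $[0,T_*)$. If $T_*<\infty$, then $\|F(t)\|_k$ is unbounded as $t\to T_*$. The problem is invariant under $SO(d)$, so $F$ is symmetric by uniqueness. Proposition \ref{apriori}, applied for all $T<T_*$, shows that $T_*=\infty$ and proves \eqref{main}.

Now let $\Om=\T$, and let all derivatives of $F_0$ belong to every $L^\infty_j$. By the first part and uniqueness, $F$ is locally bounded in time in every $L^\infty_j$. We prove the same for each derivative $\pa F$ in $(x,v)$. We use induction on the order of $\pa$ and, at fixed order, on the number of $v$-derivatives.

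Write $\pa=\pa'\pa''$ with $\pa'$ of order one. Let $h$ be a difference quotient of $\pa''F$ in the direction of $\pa'$, with step at most one. Since $Q$ commutes with translations in $x$ and $v$,
\[
(\tr+\nu[G])h=2Q_+(G,h)-\nu[h]G+S_2 .
\]
Here $G$ is the mean of $F$ and its translate if $\pa$ has order one, and $G=F$ otherwise. The source $S_2$ consists of collision terms controlled by derivatives of lower order, and of commutators with $v_1\pa_x$. The commutators are controlled by derivatives of the same order with fewer $v$-derivatives. By \eqref{crude} and the induction hypothesis, $S_2$ is bounded in every $L^\infty_j$, uniformly in the step. Applying \eqref{stepb} on successive short intervals bounds $h$ in $L^\infty_j$, uniformly in the step. This closes the induction. Time derivatives are then obtained from the equation.
\end{proof}

\section{Large-time behavior}\label{s6}

In this section $F$ and $\mu$ are as in Theorem \ref{th2}, and $f=F-\mu$. We first prove convergence in $L^1$. This is known for renormalized solutions \cite{AN}, but we also need the convergence of the collision term and of the traces.

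\begin{lemma}\label{L1}
As $t\to\infty$,
\[
\iint|f(t)|+\int_t^{t+1}\Big\{\iint|Q(F,F)|+\int_{\ga_-}|f|\,d\ga\Big\}ds\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{entropy}, $\iint F(\jb v^2+|\log F|)$ is bounded on $[0,\infty)$, and $\CD+\CI$ is integrable on $[0,\infty)$. Lemma \ref{entropy} and Proposition \ref{coll}, with initial time $t$, then give $\int_t^{t+1}(\CC+Z)\,ds\leq C$ for all $t$. The Cauchy--Schwarz and Csisz\'ar--Kullback--Pinsker inequalities give
\[
\iint|Q(F,F)|\leq2(\CC\CD)^{1/2},\qquad\int_{\ga_+}|F-zM^w|\,d\ga\leq(2Z\CI)^{1/2}.
\]
Consequently
\begin{equation}\label{vanish}
\int_t^{t+1}\Big\{\iint|Q(F,F)|+\int_{\ga_+}|F-zM^w|\,d\ga\Big\}ds\longrightarrow0 .
\end{equation}

Let $t_i\to\infty$. By symmetry, $z(t_i+s,x)$ takes one value $z_0^i(s)$ on the wall $r=r_0$ and one value $z_1^i(s)$ on the wall $r=r_1$. A free particle leaving the first wall reaches the second after a time $\tau=L/|\hat v|$, where $L\in[r_1-r_0,r_1]$ depends only on its starting point and direction. The map from starting points to endpoints preserves the measure $d\ga\,dt$. Integrating the equation along these segments and using \eqref{vanish}, we get, for every $T$,
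\[
\int_{-T}^T\int_{\ga_-\cap\{r=r_0,\ \tau\leq T\}}|z_1^i(s+\tau)-z_0^i(s)|\,M^w\,d\ga\,ds\longrightarrow0 .
\]
Polar coordinates in $\hat v$ show that the distribution of $\tau$ under $M^wd\ga$ has a density bounded below on compact subsets of $(0,\infty)$. Hence
\[
z_1^i(s')-z_0^i(s)\longrightarrow0\quad\text{in }L^1_{\rm loc}\big(\{(s,s'):s'-s\geq1\}\big).
\]
Pass to a subsequence along which the bounded sequence $\int_0^1z_0^i\,ds$ has a limit $c$. Then, in turn, $z_1^i\to c$ in $L^1_{\rm loc}([2,\infty))$, $z_0^i\to c$ in $L^1_{\rm loc}(\R)$, and $z_1^i\to c$ in $L^1_{\rm loc}(\R)$.

If $|\hat v|\geq2r_1/T$, the backward characteristic reaches a wall within time $T$. Therefore
\[
\iint\one_{|\hat v|\geq2r_1/T}\,|F(t_i)-cM^w|\leq\int_{t_i-T}^{t_i}\Big\{\iint|Q(F,F)|+\int_{\ga_-}|z-c|M^wd\ga\Big\}ds\longrightarrow0 .
\]
By the energy and entropy bounds, the integral over $|\hat v|<2r_1/T$ is small for large $T$, uniformly in $i$. So $F(t_i)\to cM^w$ in $L^1$, and conservation of mass gives $cM^w=\mu$. On $\ga_-$ we then have $f=(z-c)M^w$. Thus every sequence $t_i\to\infty$ has a subsequence along which the assertion holds, which proves the lemma.
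\end{proof}

\begin{proposition}\label{Linf}
We have $\|f(t)\|_k\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
The equation for $f$ is
\begin{equation}\label{feq}
(\tr+\nu[F])f=S,\qquad S=Q_+(F,F)-Q_+(\mu,\mu)-\mu\,\nu[f],
\end{equation}
with the boundary condition \eqref{BC}. Take $q,\beta,V_0$ from Lemma \ref{weight} with $j=k$, and let $V\geq V_0$. In this proof, constants denoted by $C$ do not depend on $V$.

{\it Step 1. Damping.} Let $\eta(t_0)$ be the essential supremum of $\int_s^t\La[|f|]\,d\tau$ over segments with $t_0\leq s<t\leq s+1$. Apply Lemma \ref{cross} to $g=|f|$, with source $|Q(F,F)|$ and $A=\ell=\infty$. By Lemma \ref{L1}, $\eta(t_0)\to0$ as $t_0\to\infty$.

There is $c_1>0$ such that $\La[\mu]\geq2c_1$ everywhere. Hence $\nu[F]\geq\La[F]\geq2c_1-\La[|f|]$. If $t_0$ is so large that $\eta=\eta(t_0)\leq c_1$, then on all segments after time $t_0$
\begin{equation}\label{damp}
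\exp\Big(-\int_s^t\nu[F]\Big)\leq e^{\eta}e^{-c_1(t-s)} .
\end{equation}
By \eqref{long}, $\vartheta\leq e^\eta\vartheta_{c_1}\leq\frac12(1+\vartheta_{c_1})$ for large $t_0$. So Lemma \ref{linear} applies to \eqref{feq} on every interval $[t_0,t_1]$, with one constant $C_1$.

{\it Step 2. The source.} We claim that, if $\|f(t)\|_k\leq N$, then
\begin{equation}\label{source}
\jb v^k|S|\leq N\big\{(q\one_{|v|>V}+V^{-1})\nu[F]+CV^{-1}\big\}+C_V(1+N)\La[|f|].
\end{equation}
In the notation of Section \ref{s2},
\[
S=2Q_+(F^\flat,f)+Q_+(f^\sharp,f^\sharp)+S_3,\qquad S_3=2Q_+(f,\mu^\sharp)-\mu\,\nu[f].
\]
The first term is estimated by \eqref{slow}. For the second, apply Lemma \ref{key} to $|f^\sharp|$ with $4\ka A^{k+1}=V^{-1}$, and use
\[
\|f^\sharp\|_{L^\infty}\leq A^k\jb v^{-k}N,\qquad\nu[|f^\sharp|]\leq\nu[F]+\nu[\mu^\sharp]\leq\nu[F]+CA .
\]
It remains to treat $S_3$. If $|v|>V$, the integral of $\mu^\sharp$ over any plane is at most $Ce^{-\beta^2|v|^2/4}$. So \eqref{carl} gives $\jb v^k|S_3|\leq CN/V$. If $|v|\leq V$, then \eqref{carl} gives
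\[
\jb v^k|S_3|\leq C_V\int\big(|v-w|^{-1}+|v-w|\big)|f(w)|\,dw .
\]
The set $\{w:|(v-w)\cdot e|\geq\delta,\ |w|\leq\delta^{-1}\}$ contributes at most $C_{V,\delta}\La[|f|]$. On its complement we use $|f|\leq N\jb w^{-k}$. For small $\delta=\delta(V)$ this part is at most $N/V$, uniformly in $|v|\leq V$ and in $e$. This proves \eqref{source}.

{\it Step 3. Conclusion.} Let $N=\sup_{t_0\leq t\leq t_1}\|f(t)\|_k$. By \eqref{damp} and \eqref{source}, condition \eqref{duh} holds with
\[
B_1=qN,\qquad B_2=CN/V+C_V\eta\,(1+N).
\]
For the last term we have divided the segment into unit time intervals and summed a geometric series. Lemma \ref{linear} gives
\[
N\leq C_1\|f(t_0)\|_k+(q+C/V+C_V\eta)N+C_V\eta .
\]
Fix $q_1\in(q,1)$. Choose $V$, and then $t_0$, so large that $q+C/V+C_V\eta\leq q_1$. Since $t_1$ is arbitrary, $N(t_0):=\sup_{t\geq t_0}\|f(t)\|_k$ is finite.

Now apply the same estimate to $\psi f$, where $\psi(t)=\min\{1,(t-t_0)/T\}$. This function vanishes at $t_0$, and its source is $\psi S+\psi'f$. By \eqref{damp}, the new term adds at most $CN(t_0)/T$ to $B_2$. Hence
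\[
N(t_0+T)\leq(q_1+C/T)N(t_0)+C_V\eta(t_0).
\]
Let $T\to\infty$ and then $t_0\to\infty$. The limit $N_\infty$ of the nonincreasing function $N(\cdot)$ satisfies $N_\infty\leq q_1N_\infty$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Proposition \ref{Linf}, the hypothesis of Lemma \ref{near} in the appendix holds from some time on, with $j=k$ and $\tilde\mu=\mu$. That lemma gives exponential decay after this time. Earlier times are covered by \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $G$ be the maximal solution with datum $G_0$, and let $\tilde\mu$ be the multiple of $\mu$ with the same mass. Then $\|\tilde\mu-\mu\|_k\leq C\delta$. We assume $\delta\leq1$.

Fix $T>0$. Suppose that $\|G-F\|_{k-1}\leq1$ on $[0,t]$ for some $t\leq T$. Iterating Proposition \ref{loc}(iii) gives $\|G\|_k\leq B$ on $[0,t]$, where $B\geq\sup_s\|F(s)\|_k$ is independent of $t$ and $\delta$. By parts (i) and (ii), $G$ exists on $[0,t+\tau(B)]$ and satisfies $\|G-F\|_{k-1}\leq C_T\delta$ there. If $C_T\delta\leq1$, finitely many such steps reach the time $T$. By Theorem \ref{th2}, we can therefore make $\|G(T)-\tilde\mu\|_{k-1}$ as small as we wish, by choosing first $T$ and then $\delta$. With the constants of Lemma \ref{near} for $j=k-1$, we arrange that
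\[
\|\tilde\mu-\mu\|_{k-1}+C_2C_*\|G(T)-\tilde\mu\|_{k-1}\leq\delta_* .
\]

Let $[T,T']$ be a compact interval of existence. Apply Proposition \ref{loc}(ii) to $G$ and the stationary solution $\tilde\mu$. It shows that $\|G-\tilde\mu\|_{k-1}$ grows at most by the factor $C_2$ on steps of some fixed length in $[T,T']$. By induction over these steps, Lemma \ref{near} applies on all of $[T,T']$, and
\[
\|G(t)-\tilde\mu\|_{k-1}\leq C_*e^{-\lambda(t-T)}\|G(T)-\tilde\mu\|_{k-1}.
\]
In particular $\|G\|_5$ stays bounded. By Proposition \ref{loc}(iii), $\|G\|_k$ cannot blow up in finite time, so $G$ is global.
\end{proof}

\section{Appendix}\label{s7}

We assume \eqref{dom} and \eqref{std}, but no symmetry of the solutions. Let $\mu$ be as in Theorem \ref{th2}, and put
\[
\nu_0=\nu[\mu]\sim\jb v,\qquad Kg=2Q_+(\mu,g)-\mu\,\nu[g],\qquad\Pi g=\mu\iint g\Big/\iint\mu .
\]
Let $U(t)$ be the solution operator of $(\tr+\nu_0-K)g=0$ with the boundary condition \eqref{BC}. It conserves mass and fixes $\mu$. We quote the following linear decay estimate, which holds in smooth bounded connected domains. See \cite[Section 7]{EGKM} for $d=1,2,3$, and \cite{Guo} for $d=3$.

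\begin{lemma}\label{quoted}
There are $C,\lambda_0>0$ and a weight $w_*(v)=\jb v^{b}e^{a|v|^2}$, with $b>4$ and $0\leq a<\frac14$, such that
\[
\big\|w_*\mu^{-1/2}U(t)g\big\|_{L^\infty}\leq Ce^{-\lambda_0t}\big\|w_*\mu^{-1/2}g\big\|_{L^\infty}\qquad\text{whenever }\Pi g=0 .
\]
\end{lemma}

We pass to polynomial weights by the splitting method of \cite{Caf,GMM}. For $d=3$, a result of this kind is due to Briant and Guo \cite{BG}.

\begin{lemma}\label{near}
Let $j>6$. There are $\delta_*,\lambda>0$ and $C_*\geq1$, depending only on $j$, $\mu$ and $\Om$, with the following property. Let $G$ be a solution on $[0,T]$, and let $\tilde\mu=\Pi G$. If
\[
\|\tilde\mu-\mu\|_j+\sup_{t\leq T}\|G(t)-\tilde\mu\|_j\leq\delta_*,
\]
then $\|G(t)-\tilde\mu\|_j\leq C_*e^{-\lambda t}\|G(0)-\tilde\mu\|_j$ for $t\leq T$.
\end{lemma}

\begin{proof}
The function $g=G-\tilde\mu$ satisfies $\Pi g=0$ and $(\tr+\nu_0-K)g=S$, where
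\[
S=Q(\tilde\mu-\mu,g)+Q(g,\tilde\mu-\mu)+Q(g,g).
\]
By \eqref{crude}, $|S|\leq C\delta_*\jb v^{1-j}\|g\|_j$. Let $\lambda=\frac12\min\{\lambda_0,\inf\nu_0\}$, and write $[h]=\sup_{t\leq T}e^{\lambda t}\|h(t)\|_j$.

By \eqref{bil} with $V=V_0$, we have $\jb v^j|Kh|\leq(q\nu_0+C)\|h\|_j$. Fix $q_1\in(q,1)$. If $V$ is large, then $q\nu_0+C\leq q_1(\nu_0-\lambda)$ for $|v|>V$. Given $h$, solve
\[
(\tr+\nu_0)g_1=\one_{|v|>V}Kh+S,\qquad g_1(0)=g(0),
\]
with the boundary condition \eqref{BC}. By \eqref{long}, Lemma \ref{linear} applies to $e^{\lambda t}g_1$ with $\alpha=\nu_0-\lambda$, and $C_1$ is independent of $T$ and $V$. It gives
\[
[g_1]\leq(1+C_1/V)q_1[h]+C\|g(0)\|_j+C\delta_*[g].
\]
Fix $V$ so large that $(1+C_1/V)q_1<1$. The affine map $h\mapsto g_1$ is then a contraction. Its fixed point, still denoted by $g_1$, satisfies $[g_1]\leq C\|g(0)\|_j+C\delta_*[g]$.

The remainder $g_2=g-g_1$ satisfies \eqref{BC} and
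\[
(\tr+\nu_0-K)g_2=\one_{|v|\leq V}Kg_1,\qquad g_2(0)=0 .
\]
By \eqref{stepb}, this problem has at most one solution bounded in $L^\infty_j$. So $g_2$ is given by Duhamel's formula, and
\[
(I-\Pi)g_2(t)=\int_0^tU(t-s)(I-\Pi)\big(\one_{|v|\leq V}Kg_1(s)\big)\,ds .
\]
The function $\one_{|v|\leq V}Kg_1$ has bounded support in $v$. Lemma \ref{quoted} therefore gives $[(I-\Pi)g_2]\leq C[g_1]$. Since $g=(I-\Pi)g_1+(I-\Pi)g_2$, we conclude that
\[
[g]\leq C\|g(0)\|_j+C\delta_*[g].
\]
For small $\delta_*$ the last term is absorbed.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar83} L. Arkeryd, $L^\infty$ estimates for the space-homogeneous Boltzmann equation, {\it J. Stat. Phys.} {\bf 31} (1983), 347--361.

\bibitem{Ar88} L. Arkeryd, Existence theorems for certain kinetic equations and large data, {\it Arch. Ration. Mech. Anal.} {\bf 103} (1988), 139--149.

\bibitem{AEP} L. Arkeryd, R. Esposito and M. Pulvirenti, The Boltzmann equation for weakly inhomogeneous data, {\it Comm. Math. Phys.} {\bf 111} (1987), 393--407.

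\bibitem{AM} L. Arkeryd and N. Maslova, On diffuse reflection at the boundary for the Boltzmann equation and related equations, {\it J. Stat. Phys.} {\bf 77} (1994), 1051--1077.

\bibitem{AN} L. Arkeryd and A. Nouri, Boltzmann asymptotics with diffuse reflection boundary conditions, {\it Monatsh. Math.} {\bf 123} (1997), 285--298.

\bibitem{BCP} A. Biryuk, W. Craig and V. Panferov, Strong solutions of the Boltzmann equation in one spatial dimension, {\it C. R. Math. Acad. Sci. Paris} {\bf 342} (2006), 843--848.

\bibitem{Bo} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, {\it Journ\'ees \'Equations aux d\'eriv\'ees partielles}, 1987.

\bibitem{BG} M. Briant and Y. Guo, Asymptotic stability of the Boltzmann equation with Maxwell boundary conditions, {\it J. Differential Equations} {\bf 261} (2016), 7000--7079.

\bibitem{Caf} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, {\it Comm. Pure Appl. Math.} {\bf 33} (1980), 651--666.

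\bibitem{Ca} T. Carleman, {\it Probl\`emes math\'ematiques dans la th\'eorie cin\'etique des gaz}, Almqvist \& Wiksells, Uppsala, 1957.

\bibitem{Ce} C. Cercignani, A remarkable estimate for the solutions of the Boltzmann equation, {\it Appl. Math. Lett.} {\bf 5} (1992), 59--62.

\bibitem{CI} C. Cercignani and R. Illner, Global weak solutions of the Boltzmann equation in a slab with diffusive boundary conditions, {\it Arch. Ration. Mech. Anal.} {\bf 134} (1996), 1--16.

\bibitem{CZ} Z. Chang and M. Zhong, Non-isothermal plane Couette flow for the Boltzmann equation in three dimensions, arXiv:2611.08159.

\bibitem{CKK} M. Choe, M.-J. Kang and C. Kim, Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks, arXiv:2605.24392.

\bibitem{CS} Y.-P. Choi and S. Song, Global large-data solutions for the BGK equation with physical collision frequency in a slab, arXiv:2610.08658.

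\bibitem{DV} L. Desvillettes and C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, {\it Invent. Math.} {\bf 159} (2005), 245--316.

\bibitem{DiL} R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, {\it Ann. of Math.} {\bf 130} (1989), 321--366.

\bibitem{DHWY} R. Duan, F. Huang, Y. Wang and T. Yang, Global well-posedness of the Boltzmann equation with large amplitude initial data, {\it Arch. Ration. Mech. Anal.} {\bf 225} (2017), 375--424.

\bibitem{DL} R. Duan and S. Liu, Compressible Navier-Stokes approximation for the Boltzmann equation in bounded domains, arXiv:1806.09796.

\bibitem{DW} R. Duan and Y. Wang, The Boltzmann equation with large-amplitude initial data in bounded domains, {\it Adv. Math.} {\bf 343} (2019), 36--109.

\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim and R. Marra, Non-isothermal boundary in the Boltzmann theory and Fourier law, {\it Comm. Math. Phys.} {\bf 323} (2013), 177--239.

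\bibitem{Gl} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, {\it Comm. Pure Appl. Math.} {\bf 18} (1965), 697--715.

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, {\it M\'em. Soc. Math. Fr.} {\bf 153} (2017).

\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, {\it Arch. Ration. Mech. Anal.} {\bf 197} (2010), 713--809.

\bibitem{Ham} K. Hamdache, Initial-boundary value problems for the Boltzmann equation: global existence of weak solutions, {\it Arch. Ration. Mech. Anal.} {\bf 119} (1992), 309--353.

\bibitem{IS} R. Illner and M. Shinbrot, The Boltzmann equation: global existence for a rare gas in an infinite vacuum, {\it Comm. Math. Phys.} {\bf 95} (1984), 217--226.

\bibitem{OA} OpenAI, Nonuniqueness for the periodic hard-sphere Boltzmann equation, preprint, 2026, \texttt{github.com/openai/math}.

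\bibitem{Ta} L. Tartar, Existence globale pour un syst\`eme hyperbolique semi-lin\'eaire de la th\'eorie cin\'etique des gaz, {\it S\'eminaire Goulaouic--Schwartz}, 1975--1976.

\bibitem{Uk} S. Ukai, On the existence of global solutions of mixed problem for non-linear Boltzmann equation, {\it Proc. Japan Acad.} {\bf 50} (1974), 179--184.

\bibitem{Wy} D. Wynter, Global well-posedness and large data estimates for the 1D Boltzmann equation, arXiv preprint.

\end{thebibliography}

\end{document}
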